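\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\nn}{\mathrm{n}}
\newcommand{\ab}{\mathrm{a}}
\newcommand{\kk}{\mathrm{k}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Uniform dissipation of correlations of cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Constantinescu proved that correlations of holomorphic Hecke cusp forms on the modular surface dissipate as the weight grows. We extend this to the whole cuspidal spectrum of $\mathrm{PSL}_2(\Z)\backslash\mathrm{PSL}_2(\R)$, uniformly over all vectors. Multiplication by a bounded continuous function of mean zero, compressed between two cuspidal representations, is a compact operator whose norm tends to zero as either representation goes to infinity. For holomorphic forms of weights $k_1\le k_2$ and smooth compactly supported test functions, the norm is $O((\log k_2)^{-1/16+\epsilon})$, and it also decays like a power of $k_2-k_1$.
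\end{abstract}

\maketitle

\section{Introduction}

The Quantum Unique Ergodicity conjecture of Rudnick and Sarnak \cite{RS} predicts that Laplace eigenfunctions of large eigenvalue spread their mass evenly. For Hecke--Maa{\ss} cusp forms on $X=\mathrm{SL}_2(\Z)\backslash\HH$ it is a theorem of Lindenstrauss \cite{Lin} and Soundararajan \cite{SoundQUE}. Holowinsky and Soundararajan \cite{HS} settled the analogue for holomorphic forms. Constantinescu \cite[Theorem 1.2]{Con} extended their result to pairs of forms, using the normalised raising operator $R_{k_1}^{k_2}$ from weight $k_1$ to weight $k_2$.

\begin{theorem}[Constantinescu]\label{old}
Let $f,g$ be $L^2$-normalised holomorphic Hecke cusp forms of weights $k_1\le k_2$, and put $F=y^{k_1/2}f$, $G=y^{k_2/2}g$. For fixed $\phi\in C_b(X)$,
\[
\ip{\phi\,R_{k_1}^{k_2}F}{G}-\delta_{f=g}\frac{\ip{\phi}{1}}{\mathrm{vol}(X)}\to0\qquad\text{as }k_2\to\infty .
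\]
\end{theorem}

For $k_1=k_2$, Huang \cite{Huang} obtained a rate $(\log k_2)^{-\delta+\epsilon}$ with $\delta=1.19\times10^{-41}$. Wattanawanichkul \cite{Wat} raised this to $\delta=\frac72-2\sqrt3=0.0358\ldots$, and allowed the level to vary. For Maa{\ss} forms, effective versions of the diagonal statement appear in \cite{E1,E2}. Zelditch \cite{Z2} showed that Quantum Unique Ergodicity controls off-diagonal terms when the gap between the eigenvalues tends to zero, and Huang \cite[\S1]{Huang} suggested that on $X$ no condition on the gap is needed.

In Theorem \ref{old} the form $g$ is never raised, and the test function has weight zero. We remove both restrictions, and also the assumption that the forms are holomorphic.

Let $\mathbf G=\mathrm{PSL}_2(\R)$, $\Gamma=\mathrm{PSL}_2(\Z)$ and $Y=\Gamma\backslash\mathbf G$. From now on inner products refer to the invariant probability measure $\mu$ on $Y$. The cuspidal part of $L^2(Y)$ is the orthogonal sum of irreducible representations $\pi$ of $\mathbf G$ consisting of Hecke eigenfunctions, which we call the \emph{cuspidal representations}. Each is generated by one of the following:
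\begin{itemize}
\item a Hecke--Maa{\ss} cusp form of weight $0$ and eigenvalue $\frac14+t^2$, $t>0$, in which case we put $\nu_\pi=it$;
\item the function $y^{k/2}f$ or its conjugate, for a holomorphic Hecke cusp form $f$ of weight $k$, in which case we put $\nu_\pi=\frac{k-1}2$.
\end{itemize}
We write $\pi_f$ for the representation generated by $y^{k/2}f$. Let $P_\pi$ be the orthogonal projection onto $\pi$. For $\phi\in C_b(Y)$ define
\[
T_{\pi,\pi'}(\phi):\pi\to\pi',\qquad v\mapsto P_{\pi'}\big((\phi-\mu(\phi))v\big).
\]
Its norm is the supremum of $|\ip{\phi v}{v'}-\mu(\phi)\ip{v}{v'}|$ over all unit vectors $v\in\pi$ and $v'\in\pi'$.

\begin{theorem}\label{main}
Fix $\phi\in C_b(Y)$. Every operator $T_{\pi,\pi'}(\phi)$ is compact, and
\[
\|T_{\pi,\pi'}(\phi)\|\to0\qquad\text{as }\max(|\nu_\pi|,|\nu_{\pi'}|)\to\infty .
\]
In particular, let $\mathcal B$ be the orthonormal basis of $L^2_{\mathrm{cusp}}(Y)$ formed by the Hecke--Maa{\ss} cusp forms of all even weights. For each $\epsilon>0$, all but finitely many pairs $(u,u')\in\mathcal B^2$ satisfy
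\[
|\ip{\phi u}{u'}-\delta_{u=u'}\,\mu(\phi)|<\epsilon .
\]
\end{theorem}

In the setting of Theorem \ref{old} we obtain a rate.

\begin{theorem}\label{hol}
Fix $\phi\in C_c^\infty(Y)$ and $\epsilon>0$. For all holomorphic Hecke cusp forms $f,g$ of weights $k_1\le k_2$,
\[
\|T_{\pi_f,\pi_g}(\phi)\|\ll_{\phi,\epsilon}(\log k_2)^{-1/16+\epsilon}.
\]
\end{theorem}

When the two parameters are far apart we save a power.

\begin{theorem}\label{gap}
Fix $\phi\in C_c^\infty(Y)$ and let $\eta=10^{-5}$. For all cuspidal representations $\pi,\pi'$,
\[
\|T_{\pi,\pi'}(\phi)\|\ll_\phi(1+|\nu_\pi-\nu_{\pi'}|)^{-\eta}.
\]
\end{theorem}

\begin{remark}
Theorem \ref{old} concerns one matrix entry of $T_{\pi_f,\pi_g}(\phi)$. Theorem \ref{hol} covers, for example, $\ip{\phi R_{k_1}^{k}F}{R_{k_2}^{k}G}$ uniformly in $k\ge k_2$. Taking $\phi$ of non-zero weight in Theorem \ref{main} gives the statement expected in \cite[Remark 1.6]{Con}, for bounded continuous test functions. Taking $u,u'$ of weight zero gives the statement suggested by Huang, for multiplication operators.
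\end{remark}

\begin{remark}
Theorem \ref{main} places no condition on the representations, the vectors or the weight of the test function. The rates, however, are far from the expected ones. In Theorem \ref{hol} one expects $k_2^{-1/2+\epsilon}$. Theorem \ref{gap} saves a power of $k_2$ as soon as $k_2-k_1\ge k_2^{\epsilon}$. For bounded $k_2-k_1$ a power saving amounts to subconvexity for $L(\frac12,f\times g\times\sigma)$ and $L(\frac12+it,f\times g)$, which we do not prove. For two Maa{\ss} forms with bounded gap we obtain no rate.
\end{remark}

If $\phi$ has a single weight, then $T_{\pi,\pi'}(\phi)$ is a weighted shift in the basis $\mathcal B$, and its norm is the supremum of its entries. We must therefore bound $\ip{\phi u}{u'}$ uniformly in the weight $2m$ of $u$. Put $N=\max(|\nu_\pi|,|\nu_{\pi'}|)$ and $D=|\nu_\pi-\nu_{\pi'}|$.

If $N+|m|$ is small compared with $ND$, we integrate by parts with the Casimir operator (Section \ref{spectral}). If $|m|$ is large compared with $N$, the raising and lowering operators show that the correlation is nearly an eigendistribution of the horocycle flow, and this makes it small (Section \ref{flows}). These two ranges give Theorem \ref{gap}.

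In the remaining range we treat holomorphic forms by the two approaches of Holowinsky and Soundararajan (Sections \ref{triple}--\ref{shifted}). The new point there is that one moment of a Laguerre function controls all the archimedean integrals, including those for three discrete series. For Maa{\ss} forms we use Lindenstrauss's measure classification. Section \ref{proofs} contains the proofs of the theorems.

The link between forms of large weight and magnetic flows goes back to Zelditch \cite{Z1}; see \cite{Lef} for the horocyclic regime on compact surfaces. We pass from diagonal to off-diagonal terms as in \cite{Z2}, with the twisted averages of Venkatesh \cite{Ven}. Theorem \ref{gap} is an archimedean relative of the level aspect bounds of Hu, Michel and Nelson \cite{HMN}.

\section{Notation}\label{notation}

We write elements of $\mathbf G$ as $\nn(x)\ab(y)\kk(\theta)$, where
\[
\nn(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad
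\ab(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\quad
\kk(\theta)=\begin{pmatrix}\cos\frac\theta2&\sin\frac\theta2\\-\sin\frac\theta2&\cos\frac\theta2\end{pmatrix}.
\]
Then $d\mu=\frac3\pi\frac{dx\,dy}{y^2}\frac{d\theta}{2\pi}$. The height $\hgt$ of a point of $Y$ is the largest $y$-coordinate of its representatives. A function has \emph{weight $2n$} if it depends on $\theta$ through a factor $e^{in\theta}$.

Let $\cS_j(\phi)$ be the largest sup norm of a derivative of $\phi$ of order at most $j$, taken along a fixed basis of left-invariant vector fields. Let $C_b^\infty(Y)$ be the space where all these norms are finite. The component $\phi_n$ of $\phi$ of weight $2n$ satisfies
\begin{equation}\label{types}
\cS_j(\phi_n)\ll_{i,j}(1+|n|)^{-i}\cS_{i+j}(\phi).
\end{equation}
The value of $\epsilon$ may change from line to line.

Let $f,g$ be holomorphic Hecke cusp forms of weights $k_1\le k_2$, with Hecke eigenvalues $\lambda_f(r),\lambda_g(r)$. These are bounded by the divisor function, by Deligne's theorem. Put
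\[
l=k_2-k_1,\qquad \cL=\log k_2,\qquad S(f,g)=L(1,\sym^2f)L(1,\sym^2g).
\]
By \cite[Lemma 2]{HS} and \cite{HL}, for every cuspidal representation $\sigma$,
\begin{equation}\label{lower}
L(1,\sym^2f)\gg(\log\log k_1)^{-3}\exp\Big(\sum_{p\le k_1}\frac{\lambda_f(p)^2-1}{p}\Big),\qquad
L(1,\sym^2\sigma)\gg(1+|\nu_\sigma|)^{-1}.
\end{equation}
We also need the weak subconvexity bounds
\begin{align}
L(\tfrac12+it,f\times g)&\ll_\epsilon(1+|t|)\,k_2^{1/2}(1+l)^{1/2}\cL^{-1+\epsilon},\label{ws1}\\
L(\tfrac12,f\times g\times\sigma)&\ll_\epsilon(1+|\nu_\sigma|)^{3}\,k_2(1+l)\,\cL^{-1+\epsilon}.\label{ws2}
\end{align}
The first is a case of \cite[Theorem 1]{SoundWeak}, since the analytic conductor satisfies $C(f\times g)\asymp k_2^2(1+l)^2$. For the second we use \cite[Theorem 1.3]{Wat}. It states that if $\Pi,\sigma$ are cuspidal on general linear groups, $\Pi$ satisfies the Ramanujan conjecture and $L(s,\Pi\times\sigma)$ is entire, then
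\[
L(\tfrac12,\Pi\times\sigma)\ll_\epsilon C(\sigma)^\epsilon\, C(\Pi\times\sigma)^{1/4}(\log C(\Pi\times\sigma))^{-1+\epsilon}.
\]
If $f\ne g$ we take $\Pi=f\boxtimes g$, which is cuspidal on $\mathrm{GL}_4$ by \cite{Ram}. If $f=g$ we take $\Pi=\sym^2f$ and use the convexity bound for the remaining factor $L(\frac12,\sigma)$.

\section{Spectral theory of weight $k$ automorphic forms}\label{spectral}

A reference for the standard facts below is \cite[\S4]{DFI}. The raising and lowering operators are the left-invariant vector fields
\[
E^+=e^{i\theta}(iy\partial_x+y\partial_y-i\partial_\theta),\qquad E^-=\overline{E^+},
\]
and the adjoint of $E^+$ is $-E^-$. The Casimir operator $\Omega=y^2(\partial_x^2+\partial_y^2)-2y\partial_x\partial_\theta$ acts on $\pi$ by the scalar $\nu_\pi^2-\frac14$.

There are no exceptional eigenvalues for $\Gamma$; in fact $|\nu_\pi|\ge1$ for all $\pi$. Hence the complement of the constants in $L^2(Y)$ is tempered. Let $\Xi(h)=\int_0^{2\pi}y(\kk(\theta)h)^{1/2}\frac{d\theta}{2\pi}$ be the Harish-Chandra function. By \cite{CHH}, if $\mu(\phi)=0$ then
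\begin{equation}\label{decay}
|\ip{\phi(\cdot\,h)}{\phi}|\le\Xi(h)\Big(\sum_n\|\phi_n\|\Big)^2\ll\Xi(h)\,\cS_1(\phi)^2 .
\end{equation}
The function $\Xi$ vanishes at infinity, and $\Xi(\nn(s))\ll(1+|s|)^{-1/2}$.

\subsection{Cusp forms}
Each $\pi$ has an orthonormal basis of vectors $u_m=u_{\pi,m}$ of weight $2m$. The index runs over $\Z$, over $m\ge k/2$, or over $m\le-k/2$, according as $\pi$ is of Maa{\ss}, holomorphic or antiholomorphic type. We put $u_m=0$ for all other $m$. We choose the phases so that, for all $m\in\Z$,
\begin{equation}\label{ladder}
E^+u_m=a_mu_{m+1},\qquad E^-u_{m+1}=-a_mu_m .
\end{equation}
Here $a_m=((m+\frac12)^2-\nu_\pi^2)^{1/2}$ if $u_m$ and $u_{m+1}$ are both non-zero, and $a_m=0$ otherwise. For a pair $\pi,\pi'$ we write $\nu,u_m,a_m$ and $\nu',u'_m,a'_m$, and we keep the notation $N,D$ of the introduction. If $\phi$ has weight $2n$, then $T_{\pi,\pi'}(\phi)u_m$ is a multiple of $u'_{m+n}$. Hence
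\begin{equation}\label{shift}
\|T_{\pi,\pi'}(\phi)\|=\sup_m|\ip{(\phi-\mu(\phi))u_m}{u'_{m+n}}| .
\end{equation}

For $f$ of weight $k$ and $m=k/2+j$, $j\ge0$, we may take
\begin{equation}\label{fourier}
u_{\pi_f,m}=e^{im\theta}\Big(\frac{\zeta(2)}{L(1,\sym^2f)}\Big)^{1/2}\sum_{r\ge1}\frac{\lambda_f(r)}{\sqrt r}\,w_{k,m}(4\pi ry)\,e(rx),
\end{equation}
where, in terms of Laguerre polynomials,
\[
w_{k,m}(y)=\Big(\frac{j!}{\Gamma(j+k)}\Big)^{1/2}y^{k/2}e^{-y/2}L_j^{k-1}(y).
\]
For $j=0$ this is the usual normalisation. The general case follows from \eqref{ladder} and the identity $y(L_j^{k-1})'+(j+k-y)L_j^{k-1}=(j+1)L_{j+1}^{k-1}$. The functions $w_{k,m}$ are orthonormal in $L^2(\R_{>0},dy/y)$, and $u_m\mapsto w_{k,m}$ is the Kirillov model. In it $\nn(x)\ab(y)$ acts by $w(\xi)\mapsto e^{ix\xi/2}w(y\xi)$.

We record two estimates valid for all cuspidal representations.

\begin{lemma}\label{tight}
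For every unit vector $v\in\pi$ and $H\ge1$,
\[
\int_{\hgt>H}|v|^2\,d\mu\ll H^{-1/2}\log 2H .
\]
\end{lemma}

\begin{proof}
This is the argument of \cite{SoundQUE}. Different weights are orthogonal on the set $\{\hgt>H\}$, so we may assume $v=u_m$. If $\lambda(r)$ are the Hecke eigenvalues, then
$v(\nn(x)\ab(y))=\sum_\pm\sum_{r\ge1}\lambda(r)r^{-1/2}W_\pm(ry)e(\pm rx)$ for some functions $W_\pm$. By Parseval the integral equals
\[
I(H)=\frac3\pi\sum_\pm\int_0^\infty|W_\pm(y)|^2\sum_{r\le y/H}\lambda(r)^2\,\frac{dy}{y^2}.
\]
By \cite[Theorem 3]{SoundQUE}, $\sum_{r\le y/H}\lambda(r)^2\le10^8H^{-1/2}(1+\log H)\sum_{r\le y}\lambda(r)^2$. Since $I(1)\le1$, the lemma follows.
\end{proof}

\begin{lemma}\label{casimir}
If $D>0$ and $\phi\in C_b^\infty(Y)$, then for all $m,m'$ and $j\ge1$,
\[
\ip{\phi u_m}{u'_{m'}}\ll_j\Big(\frac{N+|m|}{ND}\Big)^j\cS_{2j}(\phi).
\]
\end{lemma}

\begin{proof}
The operator $\Omega_\pi=\Omega-\nu^2+\frac14$ kills $\pi$. For smooth $w\in\pi$ the product rule therefore gives $\Omega_\pi(\phi w)=(\Omega\phi)w+\sum_i(X_i\phi)(X_i'w)$, with fixed left-invariant vector fields $X_i,X'_i$. Thus $\Omega_\pi^j(\phi u_m)$ is a bounded sum of products of a derivative of $\phi$ of order at most $2j$ and a derivative of $u_m$ of order at most $j$. By \eqref{ladder} its norm is $O_j((N+|m|)^j\cS_{2j}(\phi))$. Its inner product with $u'_{m'}$ is $(\nu'^2-\nu^2)^j\ip{\phi u_m}{u'_{m'}}$, and $|\nu'^2-\nu^2|\ge ND$.
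\end{proof}

\subsection{Eisenstein series}
Let $E_{2n}(\cdot,s)$ be the Eisenstein series formed by summing $y^se^{in\theta}$ over $\Gamma_\infty\backslash\Gamma$. On the line $\Re s=\frac12$ its constant term is $(y^s+\varphi_n(s)y^{1-s})e^{in\theta}$, with $|\varphi_n(s)|=1$. A function $\phi\in C_c^\infty(Y)$ of weight $2n$ has the expansion
\begin{equation}\label{expansion}
\phi-\mu(\phi)=\sum_\sigma\ip{\phi}{u_{\sigma,n}}u_{\sigma,n}+c\int_\R\ip{\phi}{E_{2n}(\cdot,\tfrac12+it)}E_{2n}(\cdot,\tfrac12+it)\,dt ,
\end{equation}
with $c$ an absolute constant. There are $O(T^2)$ cuspidal representations $\sigma$ with $|\nu_\sigma|\le T$.

\section{Integral triple product identities}\label{triple}

In Sections \ref{triple} and \ref{shifted} we take $u=u_{\pi_f,m}$ and $u'=u_{\pi_g,m'}$, both non-zero, and put $n=m'-m$. Define
\[
J(k,m)=\int_0^\infty w_{k,m}(y)^2\,y^{-3/2}\,dy,\qquad
\Lambda=\big(k_2(1+l)J(k_1,m)J(k_2,m')\big)^{1/2}.
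\]

\begin{lemma}\label{eis}
We have $\ip{E_{2n}(\cdot,\frac12+it)u}{u'}\ll_\epsilon(1+|t|)^2\Lambda\,S(f,g)^{-1/2}\cL^{-1+\epsilon}$.
\end{lemma}

\begin{proof}
Unfolding and \eqref{fourier} give
\[
\ip{E_{2n}(\cdot,s)u}{u'}=\frac{3\zeta(2)(4\pi)^{1-s}}{\pi S(f,g)^{1/2}}\,\frac{L(s,f\times g)}{\zeta(2s)}\int_0^\infty w_{k_1,m}(y)w_{k_2,m'}(y)\,y^{s-2}\,dy .
\]
For $s=\frac12+it$ the integral is at most $(J(k_1,m)J(k_2,m'))^{1/2}$ in absolute value. We conclude by \eqref{ws1} and $\zeta(1+2it)^{-1}\ll1+|t|$.
\end{proof}

\begin{lemma}\label{cusp}
For every cuspidal representation $\sigma$,
\[
\ip{u_{\sigma,n}u}{u'}\ll_\epsilon(1+|\nu_\sigma|)^2\Lambda\,S(f,g)^{-1/2}\cL^{-1/2+\epsilon}.
\]
\end{lemma}

\begin{proof}
Write $\Phi_v(h)=\ip{v(\cdot\,h)}{v}$. All three forms have level one, so Ichino's formula \cite{Ich} reads
\[
|\ip{u_{\sigma,n}u}{u'}|^2=c'\,\frac{L(\frac12,f\times g\times\sigma)}{S(f,g)L(1,\sym^2\sigma)}\int_{\mathbf G}\Phi_{u_{\sigma,n}}(h)\Phi_u(h)\overline{\Phi_{u'}(h)}\,dh ,
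\]
with $c'$ absolute. The other component of $\mathrm{PGL}_2(\R)$ does not contribute, because it exchanges holomorphic and antiholomorphic vectors. By \eqref{decay}, $|\Phi_{u_{\sigma,n}}|\le\Xi$.

We now compute as in \cite[\S3.4]{MV}. The function $|\Phi_u|$ is invariant under rotations on both sides. The definition of $\Xi$, the Kirillov model and Plancherel's theorem give
\begin{align*}
\int_{\mathbf G}\Xi\,|\Phi_u|^2\,dh&=\int_0^\infty\!\!\int_\R y^{1/2}\Big|\int_0^\infty e^{ix\xi/2}w_{k_1,m}(y\xi)w_{k_1,m}(\xi)\frac{d\xi}\xi\Big|^2\frac{dx\,dy}{y^2}\\
&=4\pi\int_0^\infty\!\!\int_0^\infty w_{k_1,m}(y\xi)^2w_{k_1,m}(\xi)^2\,\frac{d\xi}{\xi^2}\frac{dy}{y^{3/2}}=4\pi J(k_1,m)^2 .
\end{align*}
The same holds for $u'$. By Cauchy--Schwarz, the integral in Ichino's formula is at most $4\pi J(k_1,m)J(k_2,m')$. Now apply \eqref{lower} and \eqref{ws2}.
\end{proof}

\begin{proposition}\label{sound}
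If $\phi\in C_c^\infty(Y)$ has weight $2n$, then
\[
\ip{(\phi-\mu(\phi))u}{u'}\ll_\epsilon\Lambda\,S(f,g)^{-1/2}\cL^{-1/2+\epsilon}\cS_4(\phi).
\]
If $\phi$ is orthogonal to the cusp forms, then $\cL^{-1/2+\epsilon}$ may be replaced by $\cL^{-1+\epsilon}$.
\end{proposition}

\begin{proof}
Insert \eqref{expansion} and apply the two lemmas. By Cauchy--Schwarz and Bessel's inequality,
\[
\sum_\sigma(1+|\nu_\sigma|)^2|\ip{\phi}{u_{\sigma,n}}|\ll\Big(\sum_\sigma(1+|\nu_\sigma|)^{-4}\Big)^{1/2}\big(\|\phi\|+\|\Omega^2\phi\|\big)\ll\cS_4(\phi).
\]
The integral over $t$ is bounded in the same way.
\end{proof}

\section{Bounds for Fourier coefficients}\label{coefficients}

\begin{lemma}\label{laguerre}
For $m\ge k/2$,
\[
\int_0^\infty w_{k,m}(y)^2\,dy=2m,\qquad\int_0^\infty w_{k,m}(y)^2\,\frac{dy}{y^2}=\frac1{k-1},\qquad J(k,m)\ll\frac{\log(4m/k)}{\sqrt m}.
\]
\end{lemma}

\begin{proof}
Put $j=m-k/2$. We use the standard properties of Laguerre polynomials \cite[\S5.1]{Sz}. The first identity follows from the three-term recurrence. The generating function gives
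\[
L_j^{k-1}=\sum_{d=0}^j\frac{\Gamma(d+s)}{\Gamma(s)\,d!}L_{j-d}^{k-1-s}.
\]
The polynomials $L_i^{k-1-s}$ are orthogonal for the weight $y^{k-1-s}e^{-y}$, with squared norm $\Gamma(i+k-s)/i!$. Taking $s=1$ gives the second identity, since $\sum_{i\le j}\Gamma(i+k-1)/i!=\Gamma(j+k)/((k-1)j!)$. Taking $s=\frac12$ gives
\[
J(k,m)=\frac{\Gamma(j+k-\frac12)}{\Gamma(j+k)}\sum_{d=0}^j\Big(\frac{\Gamma(d+\frac12)}{\Gamma(\frac12)\,d!}\Big)^2\prod_{i=j-d+1}^j\frac{i}{i+k-\frac32}
\ll\frac1{\sqrt m}\sum_{d\ge0}\frac{\varrho^d}{d+1},
\]
where $\varrho=j/(j+k-\frac32)$. The last sum is $\ll1+\log\frac1{1-\varrho}\ll\log(4m/k)$.
\end{proof}

\begin{lemma}\label{test}
Let $\phi\in C_c^\infty(Y)$ have weight $2n$, and write $\phi(\nn(x)\ab(y))-\mu(\phi)=\sum_hb_h(y)e(hx)$. For $y,y_0>0$, $h\ne0$ and $j\ge0$,
\[
b_0(y)\ll y^{1/2}\cS_2(\phi),\qquad b_h(y)\ll_j\frac{\cS_j(\phi)}{(|h|y)^j},\qquad\sum_h\sup_{y_0\le y\le2y_0}|b_h(y)|^2\ll\cS_1(\phi)^2 .
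\]
\end{lemma}

\begin{proof}
Take constant terms in \eqref{expansion}. This gives the first bound, because
\[
\int_\R|\ip{\phi}{E_{2n}(\cdot,\tfrac12+it)}|\,dt\ll\|\phi\|+\|\Omega\phi\| .
\]
On $\theta=0$, both $y\partial_x$ and $y\partial_y$ are restrictions of left-invariant vector fields. The second bound then follows by integrating by parts in $x$. For the third, bound the supremum by a constant times $\int_{y_0}^{2y_0}(|b_h|^2+|yb_h'|^2)\,dy/y$ and apply Parseval.
\end{proof}

\section{Shifted convolution sums}\label{shifted}

Here we adapt Holowinsky's method \cite{Hol} to $u$ and $u'$. Put $B=10^5$. Throughout this section $k_2$ is large and
\begin{equation}\label{range}
l\le\cL^B,\qquad m,m'\le2k_2\cL^B .
\end{equation}
For a polynomial $P(x)$ put
\[
\cE(P)=\exp\Big(-\sum_{p\le k_2}\frac{P(|\lambda_f(p)|)+P(|\lambda_g(p)|)}{2p}\Big),\qquad\cH=\cE\big((x-1)^2\big).
\]
Then $\cE(P+P')=\cE(P)\cE(P')$, and $\cE(c)\asymp\cL^{-c}$ for constant $c$. In particular $\cL^{-1}\ll\cH\le1$. Since $k_1\asymp k_2$, \eqref{lower} gives
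\begin{equation}\label{Sbound}
S(f,g)^{-1/2}\ll_\epsilon\cL^\epsilon\,\cE(x^2-1).
\end{equation}

We use the following form of \cite[Theorem 1.2]{Hol}.

\begin{theorem}[Holowinsky]\label{sieve}
Let $\lambda_1,\lambda_2$ be multiplicative and bounded in absolute value by the divisor function $\tau$. For $x$ large and $0<|h|\le x$,
\[
\sum_{r\le x}|\lambda_1(r)\lambda_2(r+h)|\ll_\epsilon\tau(|h|)\,x(\log x)^{-2+\epsilon}\prod_{p\le x}\Big(1+\frac{|\lambda_1(p)|}p\Big)\Big(1+\frac{|\lambda_2(p)|}p\Big).
\]
\end{theorem}

Define $C_h(y)=\int_0^1(u\overline{u'})(\nn(x)\ab(y))\,e(hx)\,dx$.

\begin{lemma}\label{Ch}
For $0<|h|\le\cL^3$ and $\cL^{-2}\le y_0\le\cL$,
\[
\int_{y_0}^{2y_0}|C_h(y)|\,\frac{dy}y\ll_\epsilon\cL^\epsilon\cH .
\]
\end{lemma}

\begin{proof}
By \eqref{fourier}, the integral is
\[
\ll S(f,g)^{-1/2}\sum_{r,\,r+h\ge1}\frac{|\lambda_f(r)\lambda_g(r+h)|}{\sqrt{r(r+h)}}\,I_r,\qquad
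I_r=\int_{y_0}^{2y_0}\big(w_{k_1,m}(4\pi ry)^2+w_{k_2,m'}(4\pi(r+h)y)^2\big)\frac{dy}y .
\]
Lemma \ref{laguerre} gives $I_r\ll k_2^{-1/2}\cL$ for $r\le k_2^{1/2}$, and $I_r\ll k_2\cL^{B+2}/r$ for $r\ge k_2^2$. By the divisor bound, these two ranges contribute $O(k_2^{-1/3})$.

Split the remaining $r$ into dyadic intervals $[R,2R]$. On each of them $I_r$ is at most the integral of $w_{k_1,m}^2+w_{k_2,m'}^2$ against $dy/y$ over an interval $y\asymp Ry_0$. These integrals add up to $O(1)$, because both functions have norm one. By Theorem \ref{sieve},
\[
\frac1R\sum_{R\le r\le2R}|\lambda_f(r)\lambda_g(r+h)|\ll\cL^\epsilon\,\cE(2-2x).
\]
Together with \eqref{Sbound}, this gives the bound $\cL^\epsilon\cE(x^2-1)\cE(2-2x)=\cL^\epsilon\cH$.
\end{proof}

\begin{proposition}\label{holow}
Let $\phi\in C_c^\infty(Y)$ have weight $2n$ and support in $\{\hgt\le H\}$. The following hold with $A=A(\epsilon)$, and with implied constants depending on $H$ and $\epsilon$.
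\begin{enumerate}
\item[(i)] $\ip{(\phi-\mu(\phi))u}{u'}\ll\cL^\epsilon\cH^{1/2}\cS_A(\phi)$.
\item[(ii)] There is an incomplete Eisenstein series $\phi^*$ of weight $2n$ such that
\[
\ip{(\phi-\phi^*)u}{u'}\ll\cL^\epsilon\cH\,\cS_2(\phi).
\]
Moreover $\mu(\phi^*)=\mu(\phi)$, $\cS_j(\phi^*)\ll_{j}\cS_j(\phi)$, and $\phi^*$ is supported in a compact set depending only on $H$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Normalise $\cS_A(\phi)=1$. Fix a smooth $\psi\ge0$ supported in $[1,2]$ with $\frac3\pi\int\psi(y)y^{-2}dy=1$. Let $Q=2/\cH$, so that $2\le Q\ll\cL$, and put
\[
E^Q(z)=Q^{-1}\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\psi(Q\Im\gamma z).
\]
Apply Mellin inversion and move the contour to $\Re s=\frac12$, where $E_0(\cdot,s)\ll|s|^{3}\hgt^{1/2}$. We obtain $E^Q=1+O((\hgt/Q)^{1/2})$. Also $E^Q=0$ where $\hgt>Q$. Hence $|E^Q-1|\ll\min(\hgt/Q,1)^{1/2}$, and Lemma \ref{tight} gives
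\[
\int_Y|E^Q-1|\,|uu'|\,d\mu\ll Q^{-1/2}(\log Q)^2 .
\]
Unfolding $E^Q$, with $b_h$ as in Lemma \ref{test}, we find
\[
\ip{(\phi-\mu(\phi))u}{u'}=\frac3\pi\sum_h\int_0^\infty\frac{\psi(Qy)}{Qy}\,b_h(y)C_h(y)\,\frac{dy}y+O(Q^{-1/2}\cL^\epsilon).
\]
For every $h$ we have the trivial bound
\[
\frac3\pi\int_0^\infty\frac{\psi(Qy)}{Qy}|C_h(y)|\frac{dy}y\le\int_YE^Q|uu'|\,d\mu\ll1 .
\]
By the first two bounds of Lemma \ref{test}, the terms with $h=0$ or $|h|>Q\cL^\epsilon$ therefore contribute $O(Q^{-1/2})$, once $A$ is large. By the third bound, Cauchy--Schwarz and Lemma \ref{Ch}, the other terms contribute $O(Q^{1/2}\cL^{\epsilon}\cH)$. This proves (i).

(ii) Fix $\chi\in C_c^\infty(\HH)$ with $\sum_{\gamma\in\Gamma}\chi(\gamma z)=1$ on $\{\hgt\le H\}$. Put $\Phi=\phi\sum_{j\in\Z}\chi(z+j)$, so that $\phi$ is the sum of the translates of $\Phi$ over $\Gamma_\infty\backslash\Gamma$. Write
\[
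\Phi=e^{in\theta}\sum_h\Phi_h(y)e(hx).
\]
The $\Phi_h$ are supported in a fixed compact subinterval of $(0,\infty)$, and $\Phi_h\ll h^{-2}\cS_2(\phi)$ for $h\ne0$. Let $\phi^*$ be the incomplete Eisenstein series formed from $e^{in\theta}\Phi_0(y)$. This function is an average of left translates of $\Phi$, so $\phi^*$ has the listed properties. Unfolding gives
\[
\ip{(\phi-\phi^*)u}{u'}=\frac3\pi\sum_{h\ne0}\int_0^\infty\Phi_h(y)C_h(y)\,\frac{dy}{y^2}.
\]
For $|h|\le\cL^3$ we use Lemma \ref{Ch}. The integral of $|C_h|$ over a fixed compact interval is $O(1)$, so the remaining terms contribute $O(\cL^{-3}\cS_2(\phi))$.
\end{proof}

\section{Approximate invariance under flows}\label{flows}

We return to arbitrary $\pi,\pi'$. For $\phi\in C_b^\infty(Y)$ put
\[
c_m(\phi)=\sum_n\ip{\phi_nu_m}{u'_{m+n}},
\]
so that $c_m(\phi)\ll\cS_2(\phi)$. For real $\beta$ put
\[
X_\beta=\frac{E^+-E^-}{2i}+\beta\,\partial_\theta=\frac12\begin{pmatrix}0&1+\beta\\1-\beta&0\end{pmatrix}.
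\]
Thus $X_1$ generates the horocycle flow $\nn(s)$. For $|\beta|<1$, $X_\beta$ generates a conjugate of the diagonal subgroup.

\begin{lemma}\label{invariance}
Let $M\ge100$. Suppose that $|m|,|\nu|,|\nu'|\le M$, and that $a_j,a'_j\ge M/10$ whenever $|j-m|\le M/10$. Put
\[
\beta=\frac{m+\frac12}{a'_m},\qquad\omega=a'_m-a_m,\qquad v=\frac1{\sqrt L}\sum_{0\le j<L}u_{m+j},\qquad v'=\frac1{\sqrt L}\sum_{0\le j<L}u'_{m+j},
\]
where $L=\lfloor\sqrt M\rfloor$. Then $v,v'$ are unit vectors, and for $\phi\in C_b^\infty(Y)$,
\begin{align}
c_m(X_\beta\phi)+i\omega\,c_m(\phi)&\ll(1+|\omega|)M^{-1}\cS_6(\phi),\label{flow}\\
c_m(\phi)-\ip{\phi v}{v'}&\ll M^{-1/2}\cS_6(\phi).\label{lift}
\end{align}
\end{lemma}

\begin{proof}
First let $\phi$ have weight $2n$, and put $b=a'_{j+n}$. Pair $E^+(\phi u_j)$ with $u'_{j+n+1}$, and $E^-(\phi u_{j+1})$ with $u'_{j+n}$. The product rule and \eqref{ladder} give
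\[
a_jc_{j+1}(\phi)=b\,c_j(\phi)-c_j(E^+\phi),\qquad b\,c_{j+1}(\phi)=a_jc_j(\phi)-c_{j+1}(E^-\phi).
\]
Adding and subtracting, we get
\begin{align}
(b+a_j)\big(c_{j+1}(\phi)-c_j(\phi)\big)&=-c_j(E^+\phi)-c_{j+1}(E^-\phi),\label{rec1}\\
(b-a_j)\big(c_{j+1}(\phi)+c_j(\phi)\big)&=c_j(E^+\phi)-c_{j+1}(E^-\phi).\label{rec2}
\end{align}
By \eqref{rec1},
\begin{equation}\label{slow}
c_{j+1}(\phi)-c_j(\phi)\ll M^{-1}\cS_1(\phi)\qquad(|j-m|\le M/10).
\end{equation}
Now $L\ip{\phi v}{v'}$ is a sum of $\max(L-|n|,0)$ terms $c_{m+j}(\phi)$ with $0\le j<L$. Hence
\[
c_m(\phi)-\ip{\phi v}{v'}\ll(|n|/L+L/M)\,\cS_1(\phi).
\]

Next take $j=m$. We claim that $b-a'_m=\beta n+O(n^2/M)$. If $|n|>M/10$, then $b$, $a'_m$ and $\beta n$ are all $O(|n|)$, and the claim is trivial. Otherwise $b^2-a_m'^2=n(2m+1+n)$. This shows first that $b-a'_m\ll|n|$, and then that
\[
b-a'_m-\beta n=\frac{n^2-(b-a'_m)^2}{2a'_m}\ll\frac{n^2}M .
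\]
Insert this in \eqref{rec2}, and apply \eqref{slow} to $\phi$ and to $E^-\phi$. We obtain
\[
2(\omega+\beta n)\,c_m(\phi)=c_m\big((E^+-E^-)\phi\big)+O\big((1+|\omega|+n^2)M^{-1}\cS_2(\phi)\big).
\]
Since $\partial_\theta\phi=in\phi$, the same error term bounds $c_m(X_\beta\phi)+i\omega c_m(\phi)$. For general $\phi$ we sum both estimates over $n$, using \eqref{types}.
\end{proof}

The hypotheses of the lemma for $(\pi,\pi')$ imply those for $(\pi,\pi)$, with the same vector $v$ and with $\omega=0$.

For $S\ge1$ put $A_{S,\omega}\phi=\frac1S\int_0^Se^{i\omega s}\phi(\cdot\,\nn(s))\,ds$. By \eqref{decay},
\begin{equation}\label{L2}
\|A_{S,\omega}\phi\|\ll S^{-1/4}\cS_1(\phi)\qquad\text{if }\mu(\phi)=0 .
\end{equation}

\begin{lemma}\label{horo}
Let $\phi\in C_b^\infty(Y)$ with $\mu(\phi)=0$. For every unit vector $v\in\pi$,
\[
\int_Y|A_{S,0}\phi|\,|v|^2\,d\mu\ll S^{-1/30}\cS_1(\phi).
\]
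\end{lemma}

\begin{proof}
Normalise $\cS_1(\phi)=1$. For $q\in Y$ put
\[
\psi(q)=A_{S,0}\phi(q\,\ab(S)^{-1})=\int_0^1\phi\big(q\,\nn(s)\ab(S)^{-1}\big)\,ds .
\]
Differentiating $\psi$ along a fixed vector field $V$ differentiates $\phi$ along $\mathrm{Ad}(\ab(S)\nn(-s))V$. This equals $p(s)SX_1$, with $p$ a fixed polynomial, plus a bounded vector field. The field $SX_1$ acts on the integrand as $d/ds$, so an integration by parts gives $\cS_1(\psi)\ll1$.

Let $H=S^{1/10}$. At a point of height at most $H$, the injectivity radius is $\gg1/H$. Averaging $\psi$ over a ball of this radius and using \eqref{L2}, we find that
\[
\psi\ll H^{-1}+H^{3/2}\|\psi\|\ll S^{-1/10}\qquad\text{on }\{\hgt\le H\}.
\]
The integral in the lemma is $\int|\psi||\tilde v|^2d\mu$, where $\tilde v=v(\cdot\,\ab(S)^{-1})$ is again a unit vector of $\pi$. By Lemma \ref{tight}, the set $\{\hgt>H\}$ contributes $O(H^{-1/3})$.
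\end{proof}

\begin{proposition}\label{high}
Let $\phi\in C_b^\infty(Y)$ have weight $2n$ and mean zero. If $Z\ge1$ and $|m|\ge ZN$, then
\[
\ip{\phi u_m}{u'_{m+n}}\ll Z^{-1/48000}\,\cS_6(\phi).
\]
\end{proposition}

\begin{proof}
We may assume that $Z\ge100$, $\cS_6(\phi)=1$ and $u_m\neq0$. After complex conjugation we may also assume $m>0$. If $\pi'$ is antiholomorphic, the inner product vanishes unless $|n|\ge m\ge Z$, and then $\cS_0(\phi)\ll1/Z$.

Otherwise Lemma \ref{invariance} applies with $M=m\ge Z$. Both $a_m$ and $a'_m$ equal $m+\frac12+O(N^2/m)$. Hence $\beta=1+O(Z^{-2})$ and $\omega\ll MZ^{-2}$, and \eqref{flow} gives
\[
c_m(X_1\psi)+i\omega\,c_m(\psi)\ll Z^{-1}\cS_6(\psi)\qquad(\psi\in C_b^\infty(Y)).
\]
For $0\le s\le S$ we have $\cS_j(\psi(\cdot\,\nn(s)))\ll S^{2j}\cS_j(\psi)$. The derivative in $s$ of $e^{i\omega s}c_m(\psi(\cdot\,\nn(s)))$ is therefore $O(S^{12}Z^{-1}\cS_6(\psi))$. Averaging over $s$ and using \eqref{lift}, we obtain
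\begin{equation}\label{avg}
c_m(\psi)=\ip{(A_{S,\omega}\psi)v}{v'}+O\big(S^{13}Z^{-1/2}\cS_6(\psi)\big).
\end{equation}

Apply this first to the pair $(\pi,\pi)$ and the function $\psi-\mu(\psi)$, with $S=Z^{1/30}$. By \eqref{lift} and Lemma \ref{horo},
\begin{equation}\label{que}
\ip{\psi v}{v}=\mu(\psi)+O\big(Z^{-1/900}\cS_6(\psi)\big).
\end{equation}
Now apply \eqref{avg} to the pair $(\pi,\pi')$ and the function $\phi$, with a new $S$. Use Cauchy--Schwarz, then \eqref{que} with $\psi=|A_{S,\omega}\phi|^2$, and then \eqref{L2}. This gives
\[
|c_m(\phi)|^2\ll S^{-1/2}+S^{12}Z^{-1/900}+S^{26}Z^{-1}.
\]
We choose $S=Z^{1/12000}$.
\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{hol} and \ref{gap}}\label{proofs}

By \eqref{types} and \eqref{shift}, Theorems \ref{hol} and \ref{gap} follow once we bound
\[
c=\ip{(\phi-\mu(\phi))u_m}{u'_{m+n}}
\]
for $\phi$ of weight $2n$, uniformly in $m$ and $n$. The bound may carry a factor $\cS_A(\phi)$ and may depend on the height of the support of $\phi$. We suppress these dependencies.

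\subsection{Proof of Theorem \ref{gap}}
We may assume $D\ge1$. If $|m|\le ND^{1/2}$, then Lemma \ref{casimir} with $j=1$ gives $c\ll D^{-1/2}$. Otherwise Proposition \ref{high} gives $c\ll D^{-1/96000}$. \qed

\subsection{Proof of Theorem \ref{hol}}
Here $N=(k_2-1)/2$ and $D=l/2$. We may assume that $k_2$ is large and that $u_m,u'_{m+n}$ are non-zero. In each of the following cases $c\ll\cL^{-1}$:
\begin{itemize}
\item $l\ge\cL^B$, by the preceding proof;
\item $m\ge k_2\cL^B$, by Proposition \ref{high};
\item $|n|\ge\cL$, because $\cS_0(\phi)\ll\cS_1(\phi)/|n|$;
\item $l\ge\cL^\epsilon$ and $m\le k_2l\cL^{-\epsilon}$, by Lemma \ref{casimir} with $j\ge1/\epsilon$.
\end{itemize}
Suppose none of these holds. Then \eqref{range} is satisfied with $m'=m+n$. Since $m\ge k_1/2$, we also have $m'\asymp m\gg k_2(1+l)\cL^{-\epsilon}$. Lemma \ref{laguerre} now gives $\Lambda\ll\cL^\epsilon$. By Proposition \ref{sound} and \eqref{Sbound},
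\begin{equation}\label{first}
c\ll\cL^\epsilon\,\cE(x^2-\tfrac12).
\end{equation}

Let $\phi^*$ be as in Proposition \ref{holow}(ii). It is orthogonal to the cusp forms. Propositions \ref{sound} and \ref{holow}(i) therefore give
\[
\ip{(\phi^*-\mu(\phi^*))u_m}{u'_{m'}}\ll\cL^\epsilon\min\big(\cE(x^2),\cH^{1/2}\big)\le\cL^\epsilon\,\cE\big(\tfrac13x^2+\tfrac13(x-1)^2\big)\ll\cL^{-1/6+\epsilon}.
\]
Hence $c\ll\cL^\epsilon\cH+\cL^{-1/6+\epsilon}$. We combine this with \eqref{first}. Since
\[
\tfrac14(x^2-\tfrac12)+\tfrac34(x-1)^2=(x-\tfrac34)^2+\tfrac1{16},
\]
we have
\[
\min\big(\cE(x^2-\tfrac12),\cH\big)\le\cE(x^2-\tfrac12)^{1/4}\,\cH^{3/4}\ll\cL^{-1/16}.
\]
Thus $c\ll\cL^{-1/16+\epsilon}$. \qed

\subsection{Proof of Theorem \ref{main}}
We need the following consequence of the entropy bound of Bourgain and Lindenstrauss \cite{BL} and of the measure classification and recurrence theorems in \cite[Theorem 1.1 and \S8]{Lin}.

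\begin{theorem}[Lindenstrauss]\label{lind}
Let $v_j\in L^2(Y)$ be smooth unit vectors, each an eigenfunction of all Hecke operators. If the measures $|v_j|^2\mu$ converge weak-$*$ to a measure invariant under the diagonal subgroup, then the limit is a multiple of $\mu$.
\end{theorem}

We have $\|T_{\pi,\pi'}(\phi)\|\le2\cS_0(\phi)$. If $\phi$ vanishes on $\{\hgt\le H\}$, Lemma \ref{tight} improves this to $O(H^{-1/6}\cS_0(\phi))$. Both bounds are uniform in $\pi$ and $\pi'$. By approximation we may therefore assume that $\phi\in C_c^\infty(Y)$ has weight $2n$.

For fixed $\pi,\pi'$, Proposition \ref{high} shows that the entries of the weighted shift $T_{\pi,\pi'}(\phi)$ tend to zero. Hence this operator is compact.

Suppose that the norms do not tend to zero. Then there is a sequence of triples $(\pi,\pi',m)$ with $N\to\infty$ and $|c|\gg1$. By Theorem \ref{gap}, $D$ is bounded, and by Proposition \ref{high}, so is $|m|/N$. Since $D$ is bounded, $\nu$ and $\nu'$ are eventually both real or both imaginary. After passing to a subsequence, one of the following cases holds throughout.

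\emph{Case (i): $\nu$ and $\nu'$ are real.} If one representation is holomorphic and the other antiholomorphic, then $c=0$ as soon as $N>|n|$. Otherwise $c\to0$ by Theorem \ref{hol}, after complex conjugation if necessary. Either way we have a contradiction.

\emph{Case (ii): $\nu=it$ and $\nu'=it'$.} We have $a_j\ge\frac12(|j+\frac12|+t)$, and likewise for $a'_j$. So Lemma \ref{invariance} eventually applies with $M=N+|m|$. Moreover $|\omega|\le|t-t'|$ is bounded, and $|\beta|$ is bounded away from $1$. Pass to a subsequence along which
\[
\omega\to\omega_0,\qquad\beta\to\beta_0\in(-1,1),\qquad|v|^2\mu\to\mu_0 .
\]
By Lemma \ref{tight}, $\mu_0$ is a probability measure, and the convergence holds against all bounded continuous functions.

Apply \eqref{flow} and \eqref{lift} to the pair $(\pi,\pi)$, whose parameter $(m+\frac12)/a_m$ also tends to $\beta_0$. We get $\mu_0(X_{\beta_0}\psi)=0$ for all $\psi\in C_c^\infty(Y)$. Thus $\mu_0$ is invariant under a conjugate of the diagonal subgroup. Right translates of $v$ are still Hecke eigenfunctions, so Theorem \ref{lind} gives $\mu_0=\mu$.

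Now fix $S\ge1$ and put
\[
\phi^S=\frac1S\int_0^Se^{i\omega_0s}\big(\phi-\mu(\phi)\big)\big(\cdot\,\exp(sX_{\beta_0})\big)\,ds .
\]
Integrating \eqref{flow} for the pair $(\pi,\pi')$ and using \eqref{lift}, we find $c=\ip{\phi^Sv}{v'}+o(1)$. By Cauchy--Schwarz,
\[
\limsup|c|^2\le\lim\int_Y|\phi^S|^2|v|^2\,d\mu=\|\phi^S\|^2 .
\]
The right-hand side tends to zero as $S\to\infty$, by \eqref{decay}. This is again a contradiction, so the norms tend to zero.

Finally, given $\epsilon>0$, only finitely many pairs $(\pi,\pi')$ satisfy $\|T_{\pi,\pi'}(\phi)\|\ge\epsilon$. Each of these operators is compact, so only finitely many of its matrix entries have absolute value at least $\epsilon$. This proves the last assertion. \qed

\end{document}
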